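\documentclass[11pt,oneside]{amsart}
\usepackage[margin=23mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbf S}
\newcommand{\bA}{\mathbf A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}

\begin{document}
\title{Pointwise convergence of ergodic averages along generalized polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that ergodic averages along an arbitrary integer-valued generalized (bracket) polynomial converge almost everywhere for every $f\in L^p$, $1<p<\infty$. Several variables and several commuting transformations are allowed, and no Diophantine condition is imposed. We also obtain maximal, variational, jump and oscillation inequalities whose constants do not depend on the coefficients. This answers three questions of Daskalakis, who treated the sequences $n\lfloor n\alpha\rfloor$ with $\alpha^2\in\mathbb Q$ for $p\ge2$. The proof is a circle method built on a Weyl inequality for generalized polynomials, which we derive from the quantitative Leibman theorem of Green and Tao.
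\end{abstract}
\maketitle

\section{Introduction}
In this paper we extend Bourgain's polynomial ergodic theorem to all generalized polynomials, in the whole range $1<p<\infty$; see Theorem~\ref{Main}. We start with some background.

\subsection{Introductory remarks}
A \emph{generalized polynomial} is a function built from real polynomials by finitely many additions, multiplications and integer parts. Examples are $n\lfloor n\alpha\rfloor$ and $\lfloor\alpha n\lfloor\beta n^2\rfloor\rfloor^3-n^2$. Bergelson and Leibman \cite{BL} represented bounded generalized polynomials by orbits on nilmanifolds, and deduced that ergodic averages along integer-valued ones converge in norm. Norm convergence of the corresponding multiple averages was recently obtained by Liu \cite{Liu}.

Much less is known about pointwise convergence. Bourgain \cite{B} proved it on $L^p$, $p>1$, for ordinary polynomials, and he also treated $\lfloor P(n)\rfloor$ with $P$ a real polynomial. For integer polynomials, variational, jump and oscillation inequalities that are uniform in the coefficients were established in \cite{MST,MSZ3,MSS}. Building on the circle method of Neale \cite{NL}, Daskalakis \cite{D} proved pointwise convergence along $n\lfloor n\alpha\rfloor$ for $\alpha^2\in\Q$ and $p\ge 2$, through an $L^2$ oscillation inequality along lacunary scales. Recent work on other non-polynomial sequences includes \cite{D2,DMW}.

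Three questions are raised in \cite[Section 1.4]{D}. Does pointwise convergence hold along every generalized polynomial, or at least along $n\lfloor n\alpha\rfloor$ for every $\alpha$? Is there an $L^p$ theory for all $p>1$? Do the uniform variational, jump and oscillation inequalities hold? We answer all three affirmatively.

\subsection{Statement of results}
Let $(X,\mathcal B,\mu)$ be a $\sigma$-finite measure space with commuting invertible measure-preserving transformations $T_1,\dots,T_d$. For $\fa=(a_1,\dots,a_d)\colon\Z^k\to\Z^d$ put
\[
\bA_Nf(x)=\frac1{N^k}\sum_{n\in\{1,\dots,N\}^k}f\big(T_1^{a_1(n)}\cdots T_d^{a_d(n)}x\big).
\]

\begin{theorem}[Pointwise ergodic theorem along generalized polynomials]\label{Main}
Let $a_1,\dots,a_d$ be integer-valued generalized polynomials and let $1<p<\infty$. For every $f\in L^p(X)$ the averages $\bA_Nf$ converge $\mu$-almost everywhere and in $L^p(X)$ as $N\to\infty$.
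\end{theorem}

The statement fails for $p=1$, already for the squares \cite{BM}.

To formulate the quantitative version, we say that $\fa$ has \emph{complexity at most $K$} if each of its coordinates is one of the functions $x_1,\dots,x_K$ given by
\begin{equation}\label{chain}
x_i(n)=n_i\quad(i\le k),\qquad x_i(n)=\big\lfloor P_i(x_1(n),\dots,x_{i-1}(n))\big\rfloor\quad(k<i\le K),
\end{equation}
where the $P_i$ are real polynomials of degree at most $K$. Every tuple of integer-valued generalized polynomials has finite complexity. The coefficients of the $P_i$ are unrestricted.

For a family of numbers $F=(F_i)$ indexed by a set of integers, let
\[
V^r(F)=\sup_{i_0<\dots<i_J}\Big(\sum_j|F_{i_{j+1}}-F_{i_j}|^r\Big)^{1/r},\qquad
O_I(F)=\Big(\sum_j\max_{I_j\le i\le I_{j+1}}|F_i-F_{I_j}|^2\Big)^{1/2},
\]
where $I=(I_j)$ is a finite increasing sequence of indices. Let $N_\lambda(F)$ be the supremum of those $J$ for which there are $i_0<\dots<i_J$ with $|F_{i_{j+1}}-F_{i_j}|\ge\lambda$ for all $j$. For a family of functions we set
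\[
\bS_p(F)=\sup_{\lambda>0}\big\|\lambda N_\lambda(F)^{1/2}\big\|_p+\sup_I\|O_I(F)\|_p .
\]

\begin{theorem}[Uniform jump and oscillation estimates]\label{quant}
Let $\fa$ have complexity at most $K$ and let $1<p<\infty$. Then, for every $f\in L^p(X)$,
\begin{equation}\label{goal}
\bS_p(\bA_Nf:N\in\N)\le C_{K,p}\|f\|_p.
\end{equation}
Consequently, for every $r>2$,
\begin{equation}\label{var}
\big\|\sup_N|\bA_Nf|\big\|_p+\big\|V^r(\bA_Nf:N\in\N)\big\|_p\le C_{K,p,r}\|f\|_p .
\end{equation}
\end{theorem}

The jump inequality gives a weak type bound for $V^r$ by \cite[Lemma 2.12]{MSZ1}. Marcinkiewicz interpolation and the inequality $\sup_N|\bA_Nf|\le|\bA_1f|+V^r$ then give \eqref{var}. A sequence of finite $r$-variation converges, so \eqref{var} and dominated convergence imply Theorem~\ref{Main}. Only \eqref{goal} remains to be proved.

\subsection{Strategy}
By regrouping the transformations and adding identity maps, we may assume that $d=K$ and $\fa=(x_1,\dots,x_K)$. By Calder\'on's transference principle \cite{C} we may assume that $X=\Z^d$ and $\bA_Nf(x)=N^{-k}\sum_nf(x-\fa(n))$, with $f$ finitely supported. We keep these assumptions throughout.

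\subsubsection{Polynomial structure}
Without Diophantine conditions, the distribution of $\fa$ may change infinitely often as $N$ grows. At a fixed precision $\delta$, however, only boundedly many regimes occur, once $O(\log(1/\delta))$ dyadic scales are discarded. In each regime we divide $\N^k$ into $\delta^{-O(1)}$ cells. On a cell, $\fa(n)$ is essentially a polynomial in $n$ and in the integer part $z(n)$ of a highly equidistributed sequence in a nilpotent group. This is a multi-scale quantitative form of the representation in \cite{BL}.

\subsubsection{Major and minor arcs}
We show that an exponential sum with polynomial phase $P(n,z(n))$ is small unless $P$ is the sum of a rational polynomial and a polynomial that stays bounded along the orbit. The identity
\[
\sqrt2\,nz=n^2+z^2/2-\{n\sqrt2\}^2/2,\qquad z=\lfloor n\sqrt2\rfloor,
\]
of the kind used in \cite{NL,D}, is an instance. Thus irrational obstructions such as $(a+b\sqrt2)/q$ lie near \emph{rational} points of a space of polynomials, where nearness is measured by a norm adapted to the orbit. In that space the Ionescu--Wainger theory applies, and this is the source of the $L^p$ bounds.

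\subsubsection{Jump and oscillation estimates}
Two difficulties remain. The major arcs need not shrink in all directions as $N$ grows; Lemma~\ref{multi} deals with this by the geometry of numbers. Also, different cells have different major arcs, and cancellation may occur only after the cells are added up. In Lemma~\ref{L2} we recover this cancellation by sharing each frequency among the cells for which it is major.

Section~\ref{tools} collects the analytic tools. Section~\ref{setup} constructs the cells and the arcs, and Sections~\ref{major} and~\ref{minor} treat the major and the minor arcs. Section~\ref{input} assembles the approximation, from which Theorem~\ref{quant} is deduced in Section~\ref{final}.

\subsection{Further directions}
We do not treat averages along $\fa(n)$ with $n$ prime, or averages over boxes whose sides tend to infinity independently. The first problem calls for a version of Theorem~\ref{Weyl} with von Mangoldt weights. The second calls for a substitute for Lemma~\ref{factor}, which uses the linear ordering of the scales.

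\section{Notation and tools}\label{tools}
We write $[N]=[1,N]\cap\Z$ and $e(x)=e^{2\pi ix}$, and we use $\E$ for averages. The supremum norm of a vector is $|x|$, the distance from a real number to $\Z$ is $\|x\|$, and the sum of the entries of a multi-index is $\deg\sigma$. A rational vector has \emph{height} at most $M$ if the numerators and denominators of its entries have modulus at most $M$.

All dimensions and all degrees of polynomials will be bounded in terms of $K$. Implicit constants, small constants $c>0$ and large constants $C$ may depend on these bounds and on the Lebesgue exponents. Any other dependence is shown by a subscript. We fix an even smooth function $\varphi$ with $1_{[-1,1]}\le\varphi\le1_{[-2,2]}$.

We put $\hat f(\xi)=\sum_xf(x)e(x\cdot\xi)$. The operator with Fourier multiplier $\fm$, on a lattice or on a Euclidean space, is $T[\fm]$, and its $L^p$ norm is $\|\fm\|_{p\to p}$. We use transference \cite{C,CW} in the following form. For finitely many multipliers with integrable kernels, $L^p$ and $\bS_p$ bounds are preserved under composition with a linear map of Euclidean spaces or a continuous homomorphism of tori.

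By monotone convergence it is enough to consider $\bS_p$ on finite families. It has the following properties.
\begin{enumerate}
\item[(S1)] $\bS_p(\sum_sF^s)\lesssim\sum_s\bS_p(F^s)$, uniformly in the number of terms. For jumps this is \cite[Corollary 2.11]{MSZ1}.
\item[(S2)] $\|(\sum_i|F_i-F_{i-1}|^2)^{1/2}\|_p\le\bS_p(F)\le2\|V^2(F)\|_p$.
\item[(S3)] If a family of linear operators has $\bS_{p_0}$ and $\bS_{p_1}$ bounds $B_0$ and $B_1$, then it has $\bS_p$ bound $O(B_0^{1-\theta}B_1^\theta)$, where $1/p=(1-\theta)/p_0+\theta/p_1$ and $0<\theta<1$. Indeed, $O_I$ is sublinear and $N_\lambda(F+F')\le N_{\lambda/4}(F)+N_{\lambda/4}(F')$, so the usual proof of Marcinkiewicz's theorem applies for each fixed $I$ and $\lambda$.
\end{enumerate}
Splitting intervals into dyadic ones gives the Rademacher--Menshov inequality
\begin{equation}\label{RM}
V^2(F_i:0\le i\le2^s)\le\sqrt2\sum_{l=0}^s\Big(\sum_{0\le u<2^l}|F_{(u+1)2^{s-l}}-F_{u2^{s-l}}|^2\Big)^{1/2}.
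\end{equation}

We need the multiplier theorem of Ionescu and Wainger \cite{IW} for canonical fractions. This version is due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. We quote it from \cite[Theorem 1.9]{KMSZ}, with the trivial weight.

\begin{theorem}[Ionescu--Wainger theorem for canonical fractions]\label{IW}
Let $\ell,r,H\in\N$ with $H\ge10$, and let $\Sigma_H=\bigcup_{q\le H}q^{-1}\Z^\ell$. If a multiplier $\fm$ on $\R^\ell$ is supported in $\{|x|\le(8rH^{2r})^{-1}\}$, then for $(2r)'\le p\le2r$ and $\varepsilon>0$,
\[
\Big\|\sum_{\theta\in\Sigma_H}\fm(\cdot-\theta)\Big\|_{p\to p}\lesssim_{\ell,r,\varepsilon}H^\varepsilon\|\fm\|_{2r\to2r}.
\]
The norm on the left is taken on $\ell^p(\Z^\ell)$.
\end{theorem}

We also use a standard consequence of Minkowski's second theorem, see \cite[Chapter VIII]{Cas}.
\begin{enumerate}
\item[(R)] If all nonzero vectors of a lattice in a normed space of bounded dimension have length at least $Y$, then the lattice has a basis in which every vector of length $1$ has coordinates $O(1/Y)$.
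\end{enumerate}

\begin{lemma}[One-frequency estimate]\label{one}
Let $\psi\colon\T^d\to\T^\ell$ be a continuous homomorphism, let $\zeta_1,\dots,\zeta_s$ be linear forms on $\R^\ell$, and let $n_1,\dots,n_s\in\N$, where $\ell,s,n_i=O(1)$. Define $R_j$ on $\T^\ell$ by
\[
R_j(x)=\prod_{i\le\ell}\varphi(8x_i)\prod_{i\le s}\varphi\big(2^{jn_i}\zeta_i(x)\big),\qquad x\in[-1/2,1/2)^\ell .
\]
Then $\bS_p(T[R_j\circ\psi]f:j\in\Z)\lesssim\|f\|_p$ for $1<p<\infty$.
\end{lemma}
\begin{proof}
First consider $\Phi_j(\zeta)=\prod_i\varphi(2^{jn_i}\zeta_i)$ on $\R^s$. The jump inequality for the corresponding dilates of a smooth compactly supported kernel of integral one is \cite[Theorem 1.1]{JSW}. The difference between those dilates and $T[\Phi_j]$ is controlled by a Littlewood--Paley square function.

For oscillations, put $f_l=T[\Phi_{I_l}-\Phi_{I_{l+1}}]f$. If $I_l<j<I_{l+1}$, then $T[\Phi_j-\Phi_{I_{l+1}}]f=T[\Phi_j]f_l$. By the Fefferman--Stein inequality the oscillation has norm $\lesssim\|(\sum_l|f_l|^2)^{1/2}\|_p$, and this is $\lesssim\|f\|_p$ by Littlewood--Paley theory.

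Now transfer the estimate to $\R^\ell$ by the map $(\zeta_i)_{i\le s}$ and multiply by the fixed cutoff. Pass to $\Z^\ell$ by the sampling principle, which is \cite[Corollary 2.1]{MSW} for oscillations and \cite[Theorem 1.7]{MSZ1} for jumps. Finally, transfer by $\psi$.
\end{proof}

\section{Setting up the circle method}\label{setup}

\subsection{Equidistribution in nilpotent groups}
Let $M\ge2$ be an integer. An \emph{$M$-frame} is a nilpotent Lie algebra structure on $G=\R^m$, $m\ge0$, such that:
\begin{itemize}
\item each term of the lower central series is spanned by a final segment of the standard basis $e_1,\dots,e_m$;
\item the structure constants are integers of modulus at most $M$;
\item the Baker--Campbell--Hausdorff product is a polynomial with integer coefficients.
\end{itemize}
We regard $G$ as a group under this product. Then $(xy)_i-x_i-y_i$ depends only on coordinates of index less than $i$. Hence $\Z^m$ is a lattice, and every element of $G$ is uniquely a product $yz$ with $y\in[0,1)^m$ and $z\in\Z^m$. An \emph{$M$-subframe} of a frame $G_0$ is an $M$-frame embedded in $G_0$ by a homomorphism whose matrix has integer entries of modulus at most $M$.

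\begin{lemma}\label{frame}
Suppose that a nilpotent Lie algebra has structure constants of height at most $M$, and that a subalgebra is spanned by vectors of height at most $M$. Then the subalgebra has a basis of integer vectors of size $M^{O(1)}$ in which it is an $M^{O(1)}$-frame.
\end{lemma}
\begin{proof}
Among the spanning vectors and their iterated brackets, choose a basis adapted to the lower central series. By Cramer's rule its structure constants have height $M^{O(1)}$. Multiplying the basis by $q$ multiplies the structure constants by $q$. A suitable integer $q\le M^{O(1)}$ therefore clears all denominators, including those in the Baker--Campbell--Hausdorff formula.
\end{proof}

A \emph{horizontal character} of $G$ is a nonzero $\eta\in\Z^m$ annihilating all brackets, so that $x\mapsto\eta\cdot x$ is a homomorphism. For a real polynomial $P(t)=\sum c_\sigma t^\sigma$ on $\R^k$ put $\|P\|_N=\max_{\sigma\ne0}N^{\deg\sigma}\|c_\sigma\|$. A polynomial map $g\colon\R^k\to G$ is \emph{$(L,N)$-irrational} if $N\ge L$ and $\|\eta\cdot g\|_N>L$ for every horizontal character with $|\eta|\le L$. Given $g$, we always write
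\[
g(n)=y(n)z(n),\quad y(n)\in[0,1)^m,\quad z(n)\in\Z^m,\qquad v(n)=(n,z(n))\in\Z^{k+m}.
\]

The next result is the equal-sides case of \cite[Theorem 8.6]{GT}, proved in \cite{GTe}. For $k=1$ it is \cite[Theorem 2.9]{GT}. Its terminology is that of \cite{GT}.

\begin{theorem}[Quantitative Leibman theorem]\label{QLT}
Let $0<\delta<1/2$. Let $G/\Gamma$ be a nilmanifold of bounded dimension, with a filtration $G_\bullet$ of bounded degree and an adapted $\delta^{-1}$-rational Mal'cev basis, and let $g\in\mathrm{poly}(\Z^k,G_\bullet)$. If $(g(n)\Gamma)_{n\in[N]^k}$ is not $\delta$-equidistributed, then some nontrivial horizontal character $\eta$ of $G/\Gamma$ satisfies $|\eta|+\|\eta\circ g\|_{C^\infty[N]^k}\lesssim\delta^{-O(1)}$.
\end{theorem}

\begin{lemma}[Equidistribution]\label{equi}
Let $G=\R^m$ be an $M$-frame and let $g$ be $(L,N)$-irrational. Let $q\in[M]$ and $b\in\Z^{k+m}$, let $B\subseteq[0,1]^{k+m}$ be convex, and let $F$ be an $M$-Lipschitz function on $[0,1]^{k+m}$ with $|F|\le1$. Then
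\[
\E_{n\in[N]^k}1_{v(n)\equiv b\ (\mathrm{mod}\ q)}\,(1_BF)\big(n/N,y(n)\big)=q^{-k-m}\int_BF+O\big(M^{O(1)}L^{-c}\big).
\]
Moreover, if the largest coefficient of a polynomial $P$ has modulus $1$, then for $\tau\ge0$,
\begin{equation}\label{sublevel}
\E_{n\in[N]^k}1_{|P(n/N,y(n))|\le\tau}\lesssim\tau^c+M^{O(1)}L^{-c}.
\end{equation}
\end{lemma}
\begin{proof}
Since $M$ may be increased, it suffices to obtain the error $O(1/M)$ when $L\ge M^C$. Partition the unit cube into cubes of side $M^{-2}$. On each of them $F$ varies by $O(1/M)$, and those meeting $\partial B$ have total volume $O(M^{-2})$. So it suffices to treat the case where $F=1$ and $B=B_1\times B_2$ is one of these cubes, with error $O(M^{-C_1})$ for any prescribed constant $C_1$. The cubes and residue classes partition $[N]^k$ into $M^{O(1)}$ parts, so a lower bound is enough.

Write $b=(b_1,b_2)$ with $|b|\le q$. The set of $n\in NB_1$ congruent to $b_1$ contains a set $n_0+q[N']^k$ with $|n_0|\le N$ and $N'=N/(qM^2)+O(1)$. Reduction modulo $q$ is a homomorphism on the group $\Z^m$, with kernel $\Gamma_q=q\Z^m$. The conditions $y(n)\in B_2$ and $z(n)\equiv b_2$ therefore say that $g(n)\in B_2b_2\Gamma_q$. This subset of $G/\Gamma_q$ has measure $q^{-m}|B_2|$.

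The vectors $qe_i$ form a $qM$-rational Mal'cev basis for $G/\Gamma_q$. As filtration we take the lower central series with each term repeated $O(1)$ times, so that $g$ is a polynomial sequence for it. By the comparison of the metric with coordinates \cite[Lemma A.4]{GT}, the indicator of $B_2b_2\Gamma_q$ has a minorant with Lipschitz norm $M^{O(1)}$ whose integral is smaller by at most $M^{-C_1}$. We are therefore done if $(g(n_0+qn')\Gamma_q)_{n'\in[N']^k}$ is $M^{-C_2}$-equidistributed, for a suitable $C_2$.

If it is not, Theorem~\ref{QLT} gives a horizontal character $\eta$ of $G$, with $|\eta|\le M^{O(1)}$, such that $q^{-1}\eta\cdot g(n_0+qn')$ is the sum of a constant, an integer-valued polynomial, and a polynomial whose coefficient of $(n')^\sigma$ has modulus at most $M^{O(1)}N^{-\deg\sigma}$. Substitute $n'=(n-n_0)/q$ and clear denominators. We get $\|q'\eta\cdot g\|_N\le M^{O(1)}$ for a positive integer $q'\le M^{O(1)}$. This contradicts irrationality if $C$ is large.

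For \eqref{sublevel}, recall that $\{|P|\le\tau\}$ has measure $O(\tau^c)$ in the unit cube \cite{CaW}. Apply the first assertion to $\varphi(P/\tau')$, where $\tau'=\max(\tau,L^{-c'})$ and $c'$ is small.
\end{proof}

\subsection{Factorization at all scales}
The following lemma adapts the factorization argument of \cite[Sections 9 and 10]{GT} to a whole range of scales.

\begin{lemma}\label{factor}
Let $G_0$ be an $M_0$-frame, let $g_0\colon\R^k\to G_0$ be polynomial, and let $A\ge1$ and $N_0\in\N$. Then $[N_0]$ can be partitioned into $O(1)$ intervals with the following property. For each interval there are an integer $M\in[M_0,M_0^{O_A(1)}]$, an $M$-subframe $G$, and a factorization $g_0=\epsilon g\rho$ into polynomial maps such that, for all $N$ in the interval:
\begin{enumerate}
\item[\rm(i)] $|\epsilon|\le M$ on $[0,N]^k$;
\item[\rm(ii)] the coefficients of $\rho$ are rational, with a common denominator at most $M$;
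\item[\rm(iii)] $g$ takes values in $G$, and it is $(M^A,N)$-irrational in $G$ if $N\ge M^A$.
\end{enumerate}
The degrees of $\epsilon,g,\rho$ are bounded independently of $A$.
\end{lemma}
\begin{proof}
We work downwards from $N_0$, starting with the trivial factorization $g=g_0$. Suppose that $g$ takes values in an $M$-subframe $G$, and that (i) and (ii) hold for $N\le N_1$. Let $N_2$ be the largest $N\in[N_1]$ for which some horizontal character $\eta$ of $G$ satisfies $|\eta|\le M^A$ and $\|\eta\cdot g\|_N\le M^A$. If there is none, then $[N_1]$ is the last interval. Otherwise the present factorization serves for $(N_2,N_1]$.

In the latter case write $\eta\cdot g=P+P'$, where $|P|\lesssim M^A$ on $[0,N_2]^k$ and $P'$ has integer coefficients. Choose $i$ with $\eta_i\ne0$ and put $x=e_i/\eta_i\in G$. Replace $\epsilon$, $g$ and $\rho$ by
\[
\epsilon\cdot(Px),\qquad (Px)^{-1}\,g\,(P'x)^{-1},\qquad (P'x)\cdot\rho,
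\]
where $Px$ and $P'x$ are scalar multiples. The new middle factor takes values in $\ker\eta$, which is an $M^{O(A)}$-subframe by Lemma~\ref{frame}. Properties (i) and (ii) hold for $N\le N_2$ with $M^{O(A)}$ in place of $M$. The dimension has dropped, so there are at most $\dim G_0$ such steps.
\end{proof}

\subsection{The polynomial structure}
We shall use the next observation twice, to show that many cells together produce few exceptional scales.

\begin{lemma}[Clustering]\label{cluster}
Let $\alpha\in\R^s$, $s=O(1)$, and $M\ge2$. There is a set $\Xi$ of at most $s$ real numbers such that $\log_2|x\cdot\alpha|$ is within $O(\log M)$ of $\Xi$ whenever $x\in\Q^s$ has height at most $M$ and $x\cdot\alpha\ne0$.
\end{lemma}
\begin{proof}
List these vectors in increasing order of $|x\cdot\alpha|$. Let $x^1,x^2,\dots$ be those that are not in the span of their predecessors; there are at most $s$ of them. Given $x$, let $x^i$ be the last of them that precedes or equals $x$. Then $x$ is a combination of $x^1,\dots,x^i$, with coefficients of size $M^{O(1)}$ by Cramer's rule. Hence $|x^i\cdot\alpha|\le|x\cdot\alpha|\le M^{O(1)}|x^i\cdot\alpha|$.
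\end{proof}

Let $g$ be a polynomial map into a frame $\R^m$, and let $Q\in\N$. The set $\{t\in(0,\infty)^k:|t|=1\}$ consists of $k$ faces of the unit cube. Partition it into $kQ^{k-1}$ cubes $\Theta$ of dimension $k-1$ and side $1/Q$; for $k=1$ it is a single point. Partition $[0,1)^m$ into $Q^m$ half-open cubes $Y$ of side $1/Q$. A \emph{$Q$-cell} is a set
\[
\omega=\{n\in\N^k:\ n/|n|\in\Theta,\ y(n)\in Y,\ v(n)\equiv b\ (\mathrm{mod}\ Q)\},
\]
indexed by the triple $(\Theta,Y,b)$. We fix a point $\vartheta_\omega\in\Theta$, and let $y_\omega$ be the lower corner of $Y$.

\begin{proposition}[Polynomial structure]\label{structure}
Let $A\ge1$, $0<\delta\le1/2$ and $J\in\N$. After $O_A(\log(1/\delta))$ elements are removed, $\{0,\dots,J\}$ splits into $O(1)$ intervals $\cJ$. For each of them there are
\begin{itemize}
\item positive integers $Q\le M$ with $\delta^{-1}\le M\le\delta^{-O_A(1)}$,
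\item an $M$-frame $G=\R^m$ and a polynomial map $g\colon\R^k\to G$ that is $(M^A,2^j)$-irrational for all $j\in\cJ$,
\item a polynomial map $U\colon\R^{k+m}\times\R^d\to\R^d$ and, for each $Q$-cell $\omega$, a vector $\kappa_\omega\in\Q^d$ of height at most $M$,
\end{itemize}
such that the maps $U_\omega=U(\cdot,\kappa_\omega)$ have the following properties.
\begin{enumerate}
\item[\rm(i)] $QU_\omega$ has integer coefficients, and $U_\omega(v(n))\in\Z^d$ for $n\in\omega$.
\item[\rm(ii)] If $j\in\cJ$, then all but at most $\delta2^{jk}$ points $n\in[2^j]^k$ satisfy $\fa(n)=U_\omega(v(n))$, where $\omega$ is the cell containing $n$.
\end{enumerate}
All dimensions and degrees are bounded independently of $A$.
\end{proposition}
\begin{proof}
\textbf{Step 1: A nilpotent group.} Give the variable $x_i$ the weight $(K+1)^i$. Let $G_0$ be the group of maps
\[
x\mapsto\big(x_i+p_i(x_1,\dots,x_{i-1})\big)_{i\le d}
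\]
of $\R^d$, where $p_i$ is a real polynomial of weighted degree less than $(K+1)^i$. It acts faithfully and unipotently on the polynomials of weighted degree at most $(K+1)^K$. It is therefore a simply connected nilpotent Lie group, and monomial vector fields form a rational basis of its Lie algebra. By Lemma~\ref{frame} we may regard $G_0$ as an $O(1)$-frame. Its action on $\R^d$ is then a fixed polynomial map with rational coefficients.

With $P_i$ as in \eqref{chain}, define $g_0(t)\in G_0$ by
\[
g_0(t)x=\big(x_1-t_1,\dots,x_k-t_k,\ x_{k+1}-P_{k+1}(x),\dots,x_K-P_K(x)\big).
\]
Then $\fa(n)$ is the unique $x\in\Z^d$ with $g_0(n)x\in(-1,0]^d$.

Apply Lemma~\ref{factor} with $N_0=2^J$, with an integer $M_0\ge1/\delta$ of size $O(1/\delta)$, and with a large exponent $A_1=O_A(1)$. Fix one of the resulting intervals, call its parameter $M_1$, and let $g_0=\epsilon g\rho$ be its factorization. We consider the $j$ for which $2^j$ lies in this interval, and discard those with $2^j<M_1^{A_1}$. In Steps 2 and 3, $n$ lies in $[2^j]^k$ for such a $j$.

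\textbf{Step 2: A finite list of polynomial formulas.} Put
\[
\kappa(n)=z(n)\rho(n)\fa(n),\qquad U((t,z),\kappa)=\rho(t)^{-1}z^{-1}\kappa .
\]
The vectors $\kappa(n)$ have a common denominator of size $M_1^{O(1)}$. They are bounded by $M_1^{O(1)}$, because $\epsilon(n)y(n)\kappa(n)\in(-1,0]^d$. So they lie in a set $\mathcal K$ of $M_1^{O(1)}$ vectors of height $M_1^{O(1)}$. Also, there is a positive integer $Q_0\le M_1^{O(1)}$ such that $Q_0U(\cdot,\kappa)$ has integer coefficients for all $\kappa\in\mathcal K$.

We have $\fa(n)=U(v(n),\kappa(n))$. By the uniqueness in Step 1, $\kappa(n)$ is the only $\kappa\in\mathcal K$ satisfying
\begin{equation}\label{two}
U(v(n),\kappa)\in\Z^d\qquad\text{and}\qquad\epsilon(n)y(n)\kappa\in(-1,0]^d .
\end{equation}
Let $Q=Q_0M_1^{C_1}$ with $C_1$ a large integer. The first condition in \eqref{two} depends only on the $Q$-cell of $n$. The second depends only on the signs at $(n,y(n))$ of the polynomials
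\[
(t,y)\mapsto(\epsilon(t)y\kappa)_i,\qquad (t,y)\mapsto(\epsilon(t)y\kappa)_i+1\qquad(\kappa\in\mathcal K,\ i\le d).
\]
Let $\mathcal F$ be the set of those that are not identically zero. Then $|\mathcal F|\le M_1^{O(1)}$.

\textbf{Step 3: Fixing the signs.} For $P\in\mathcal F$ write $P=\sum_iP^{(i)}$, with $P^{(i)}$ homogeneous of degree $i$ in $t$. Let $s_i(P)$ be the largest modulus of a coefficient of $P^{(i)}$. All these coefficients are rational combinations, of height $M_1^{O(1)}$, of $1$ and the $O(1)$ coefficients of the map $(t,x)\mapsto\epsilon(t)x$. By Lemma~\ref{cluster}, the numbers $\log_2s_i(P)$ with $s_i(P)\neq0$ all lie within $O(\log M_1)$ of a single set of $O(1)$ points. The same is then true of the real solutions $j$ of all the equations $2^{ji}s_i(P)=2^{ji'}s_{i'}(P)\ne0$, $i\ne i'$.

We may thus delete $O(1)$ intervals of length $O(\log Q)$ so that the following holds on each remaining interval $\cJ$. For every $P\in\mathcal F$ there is an index $i$, with $s_i(P)\neq0$, such that
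\[
2^{ji'}s_{i'}(P)\le Q^{-1}2^{ji}s_i(P)\qquad(i'\ne i,\ j\in\cJ).
\]
For $j\in\cJ$, $n\in\omega\cap[2^j]^k$ and $t=n/2^j$ it follows that
\[
\frac{P(n,y(n))}{2^{ji}s_i(P)}=\frac{P^{(i)}(t,y(n))}{s_i(P)}+O(Q^{-1})=|t|^i\,\frac{P^{(i)}(\vartheta_\omega,y_\omega)}{s_i(P)}+O(Q^{-1}).
\]
Call $n\in\omega\cap[2^{\max\cJ}]^k$ \emph{regular} if $P(n,y(n))$ and $P^{(i)}(\vartheta_\omega,y_\omega)$ have the same sign for every $P\in\mathcal F$. If $n\in[2^j]^k$ is not regular, then $|P^{(i)}(n/2^j,y(n))|\lesssim s_i(P)/Q$ for some $P$. By \eqref{sublevel}, the proportion of such points is at most $M_1^{O(1)}(Q^{-c}+M_1^{-cA_1})$. This is at most $\delta$ if $C_1$ and $A_1$ are large.

By \eqref{two}, $\kappa(n)$ is constant on the regular points of a cell $\omega$, and we call this value $\kappa_\omega$. If $\omega$ has no regular point, put $\kappa_\omega=\kappa(n)$ for any $n\in\omega\cap[2^{\max\cJ}]^k$; such a point exists by Lemma~\ref{equi}. Now (i) and (ii) hold. Finally, let $M$ be a fixed power of $M_1$ exceeding $Q$ and the heights of the $\kappa_\omega$. Its exponent does not depend on $A_1$, so we can choose $A_1$ with $M_1^{A_1}\ge M^A$.
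\end{proof}

\subsection{Major and minor arcs}\label{arcs}
To handle short variations at the end, we work with averages over shells. Fix $0<h\le1/2$, $J\in\N$, and integers
\begin{equation}\label{shells}
0\le N_j^-<N_j^+\le2^j,\qquad N_j^+-N_j^-\ge h2^j\qquad(0\le j\le J).
\end{equation}
Put
\[
S_j=[N_j^+]^k\setminus[N_j^-]^k,\qquad\fm_j(\xi)=\E_{n\in S_j}e(\xi\cdot\fa(n)).
\]
Let $0<\delta\le h$, and apply Proposition~\ref{structure} with $\delta^{k+1}$ in place of $\delta$. Fix one of the intervals $\cJ$ with its data. Write $j_0=\min\cJ$, $\cJ'=\cJ\setminus\{j_0\}$ and $L=M^A$, and let $\Omega$ be the set of cells. Since $|S_j|\ge h^k2^{jk}$, for $j\in\cJ$ we have
\begin{equation}\label{cells}
\fm_j=\E_{\omega\in\Omega}\fm_j^\omega+O(\delta),\qquad\text{where}\quad\fm_j^\omega(\xi)=|\Omega|\,\E_{n\in S_j}1_\omega(n)\,e\big(\xi\cdot U_\omega(v(n))\big).
\end{equation}

We need two more parameters: a degree $D=O(1)$ with $D\ge\max(1,\deg U)$, and a sufficiently large power of two $H$ with $M\le H\le M^{O(1)}$. They are chosen in Proposition~\ref{minorprop}, and these bounds do not depend on $A$. The constant $A$ is chosen last. We may therefore assume that $L$ exceeds any fixed power of $H$.

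Let $\cP$ be the space of real polynomials on $\R^{k+m}$ of degree at most $D$ that vanish at $0$, and let $\ell=\dim\cP$. Let $\Lambda$ be the lattice of those $\beta\in\cP$ for which $Q\beta$ has integer coefficients, and put $\Sigma_H=\bigcup_{q\le H}q^{-1}\Lambda$. The linear map
\[
\iota_\omega\colon\R^d\to\cP,\qquad\iota_\omega\xi=\xi\cdot\big(U_\omega-U_\omega(0)\big),
\]
sends $\Z^d$ into $\Lambda$. For $\beta\in\cP$ write
\[
\beta^*(t,y)=\beta\big(t,y^{-1}g(t)\big)=\sum_{\sigma,\tau}\beta_{\sigma,\tau}t^\sigma y^\tau,
\]
so that $\beta(v(n))=\beta^*(n,y(n))$. Here $(\sigma,\tau)$ runs over all pairs of multi-indices up to a fixed degree. Define
\[
|\beta|_j=\max_{(\sigma,\tau)\ne0}2^{j\deg\sigma}|\beta_{\sigma,\tau}|,\qquad
\langle\beta\rangle_j=\max_{\sigma\ne0,\ \tau}2^{j\deg\sigma}|\beta_{\sigma,\tau}|.
\]
The map $(t,y)\mapsto(t,y^{-1}g(t))$ is a bijection of $\R^{k+m}$, so $|\cdot|_j$ is a norm. It is nondecreasing in $j$, and $2\langle\beta\rangle_j\le\langle\beta\rangle_{j+1}\lesssim\langle\beta\rangle_j$. The \emph{major arcs} are
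\[
\mathfrak M_j=\Sigma_H+\{\beta\in\cP:|\beta|_j\le H\},
\]
and the \emph{minor arcs} are their complement in $\cP$.

\begin{lemma}[Separation]\label{sep}
Every nonzero $\beta\in\Lambda$ satisfies $|\beta|_{j_0}\ge L^c$.
\end{lemma}
\begin{proof}
The numbers $Q\beta^*(n,y(n))$, $n\in[2^{j_0}]^k$, are integers, so they take $O(1+Q|\beta|_{j_0})$ values. Since $\beta^*$ is not constant, \eqref{sublevel} with $\tau=0$ shows that each value is taken on a proportion $O(M^{O(1)}L^{-c})$ of the points. The claim follows because $A$ is large.
\end{proof}

In particular, the sets $\theta+\{|\beta|_{j_0}\le2H\}$, $\theta\in\Sigma_H$, are pairwise disjoint. By (R) we may identify $(\cP,\Lambda)$ with $(\R^\ell,\Z^\ell)$ in such a way that
\begin{equation}\label{small}
|\beta|\le L^{-c}|\beta|_{j_0}\qquad(\beta\in\cP).
\end{equation}
Under this identification $\Sigma_H$ is the set in Theorem~\ref{IW}.

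\section{Major arc estimates}\label{major}
In this section the cell $\omega$, with data $(\Theta,Y,b)$, is fixed.

\subsection{Major arc approximation}
The continuous factor $V_j^\omega(\beta)$ is the mean value of $e(\beta^*(t,y)-\beta^*(0,y_\omega))$ over the convex set
\[
\{t:\ N_j^-<|t|\le N_j^+,\ t/|t|\in\Theta\}\times Y .
\]
In place of a Gauss sum we use the mean value $\nu_\omega(\xi)$ of $e(\xi\cdot U_\omega(v(n)))$ over
\[
\{n\in\omega:\ |n|\le2^{j_0}H^{-2},\ |y(n)-y_\omega|\le H^{-2}\}.
\]
This set is nonempty by Lemma~\ref{equi}. So $\nu_\omega$ is the Fourier transform of a probability measure on $\Z^d$.

\begin{proposition}\label{majorprop}
Let $j\in\cJ$. If $\iota_\omega\xi=\theta+\beta$ with $\theta\in\Sigma_H$ and $|\beta|_j\lesssim H$, then
\[
\fm_j^\omega(\xi)=\nu_\omega(\xi)V_j^\omega(\beta)+O(1/H).
\]
\end{proposition}
\begin{proof}
Choose $q\le H$ with $q\theta\in\Lambda$. We have
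\[
e\big(\xi\cdot U_\omega(v(n))\big)=e\big(\xi\cdot U_\omega(0)+\theta(v(n))\big)\,e\big(\beta^*(n,y(n))\big).
\]
The first factor depends only on $v(n)$ modulo $qQ$. Let $\mathsf g$ be its mean over the residues congruent to $b$ modulo $Q$. The second factor is an $O(H)$-Lipschitz function of $(n/2^j,y(n))$. The convex set defining $V_j^\omega$ has volume $Q^{k+m}|S_j|/|\Omega|$. Applying Lemma~\ref{equi} to each residue class modulo $qQ$, we obtain
\[
\fm_j^\omega(\xi)=\mathsf g\,e(\beta^*(0,y_\omega))V_j^\omega(\beta)+O(H^{O(1)}L^{-c}).
\]
On the set defining $\nu_\omega$ we have $\beta^*(n,y(n))=\beta^*(0,y_\omega)+O(1/H)$. So the same lemma gives $\nu_\omega(\xi)=\mathsf g\,e(\beta^*(0,y_\omega))+O(1/H)$.
\end{proof}

\subsection{Estimates for the continuous factor}
The proof of the next lemma is the bootstrapping argument of \cite{NSW,DR}.

\begin{lemma}\label{curve}
Let $s=O(1)$. For finitely many $j$, let $I_j\subseteq[0,2^j]$ be an interval of length at least $h2^j$, and let $\sigma_j$ be the image of normalized Lebesgue measure on $I_j$ under $t\mapsto(t,t^2,\dots,t^s)$. Then for $1<p<\infty$,
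\[
\Big\|\Big(\sum_j|\sigma_j*f_j|^2\Big)^{1/2}\Big\|_p\lesssim\log(1/h)\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p .
\]
\end{lemma}
\begin{proof}
By duality we may assume that $p\le2$. Let $B_p\ge1$ be the $L^p$ norm of $f\mapsto\sup_j\sigma_j*|f|$. The maximal theorem for the moment curve \cite[Chapter XI]{St} gives $B_p\lesssim1/h$. The operator in the statement has norm at most $1$ on $L^p(\ell^p)$ and at most $B_p$ on $L^p(\ell^\infty)$. Its norm on $L^p(\ell^2)$ is therefore at most $B_p^{1/2}$.

Let $\Phi_j(\zeta)=\prod_{i\le s}\varphi(2^{ji}\zeta_i)$ and $\Psi_j=\Phi_{j-1}-\Phi_j$. Then
\[
\sup_j|\sigma_j*f|\le\sup_j|T[\Phi_j]f|+\sum_{i\in\Z}\Big(\sum_j\big|T[(\hat\sigma_j-\Phi_j)\Psi_{j+i}]f\big|^2\Big)^{1/2}.
\]
By Littlewood--Paley theory and the preceding bound, the $i$th square function has $L^p$ operator norm $O(B_p^{1/2})$. Its $L^2$ operator norm is $O(h^{-1}2^{-c|i|})$, by the mean value theorem for $i\ge0$ and by van der Corput's lemma for $i<0$. Interpolating with an exponent in $(1,p)$ gives the bound $O(h^{-1}2^{-c|i|})$ on $L^p$ as well. Summing the smaller of the two bounds yields $B_p\lesssim B_p^{1/2}\log(1/h)$, which proves the lemma.
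\end{proof}

Define $l\in\N$ by $2^l=H^2$. For $\beta\in\cP$ put
\[
\Phi_j(\beta)=\prod_{(\sigma,\tau)\ne0}\varphi\big(2^{j\deg\sigma}\beta_{\sigma,\tau}/H\big),\qquad
W_j^\omega=(V_j^\omega-V_{j-1}^\omega)(\Phi_{j-1}-\Phi_{j+l})\quad(j\in\cJ').
\]
Then $|W_j^\omega|\le2$, and $W_j^\omega$ vanishes outside
\[
Z_j=\{\beta\in\cP:\ |\beta|_{j-1}\le2H,\ \langle\beta\rangle_{j+l}\ge H\}.
\]
Note that
\begin{equation}\label{annulus}
H^{-O(1)}\le\langle\beta\rangle_j\le H^{O(1)}\qquad(\beta\in Z_j).
\end{equation}

\begin{proposition}\label{cont}
If $|\gamma_j|\le1$ and $1<p<\infty$, then $\|\sum_{j\in\cJ'}\gamma_jW_j^\omega\|_{p\to p}\lesssim(\log H)^2$ on $\R^\ell$.
\end{proposition}
\begin{proof}
By transference we may treat the $\beta_{\sigma,\tau}$ as independent variables. The factors of $\Phi_j$ with $\sigma=0$ form a fixed multiplier of norm $O(1)$. Once they are removed, $\Phi_{j-1}-\Phi_{j+l}$ telescopes into $l+1$ nonisotropic Littlewood--Paley multipliers in the variables with $\sigma\ne0$. By Littlewood--Paley theory, it suffices to show that $(f_j)\mapsto(T[V_j^\omega]f_j)$ has norm $O(\log H)$ on $L^p(\ell^2)$.

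Write $t=\varrho\vartheta$ with $\vartheta\in\Theta$. In the definition of $V_j^\omega$, the variable $\varrho$ has density at most $k/(N_j^+-N_j^-)$ on $(N_j^-,N_j^+]$, and the distribution of $(\vartheta,y)$ does not depend on $j$. For fixed $(\vartheta,y)$ the terms with $\sigma=0$ contribute a translation. The curve $\varrho\mapsto(\varrho^{\deg\sigma}\vartheta^\sigma y^\tau)_{\sigma\ne0,\tau}$ is an injective linear image of a moment curve. The claim follows from Lemma~\ref{curve}, Fubini's theorem and Minkowski's inequality, since $1/h\le H$.
\end{proof}

\section{Minor arc estimates}\label{minor}
The minor arc bound rests on the following Weyl inequality. Its statement and proof do not use the data fixed in Subsection~\ref{arcs}.

\begin{theorem}[Weyl inequality]\label{Weyl}
There is $C=O(1)$ with the following property. Let $G=\R^m$ be an $M$-frame and let $g$ be $(M^C,N)$-irrational. Let $B\subseteq[0,1]^{k+m}$ be convex, and let $P$ be a real polynomial of bounded degree on $\R^{k+m}$ with
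\[
\big|\E_{n\in[N]^k}1_B(n/N,y(n))\,e\big(P(v(n))\big)\big|\ge1/M .
\]
Then there is a polynomial $R$ of degree $O(1)$, whose coefficients are rational with a common denominator at most $M^C$, such that
\[
\big|(P-R)\big(t,y^{-1}g(t)\big)\big|\le M^C\qquad\text{for all }t\in[0,N]^k,\ y\in[0,1]^m .
\]
\end{theorem}
\begin{proof}
By Lemma~\ref{equi} we may replace $1_B$ by a smooth function $\phi$ with values in $[0,1]$, compact support in $(0,1)^{k+m}$ and gradient of size $M^{O(1)}$. The lower bound becomes $1/(2M)$.

\textbf{Step 1: A larger group.} Give the coordinate $x_i$ of $G$ weight $s$ if $e_i$ lies in the $s$th term of the lower central series but not in the next. Let $\cV$ be the space of polynomials on $G$ up to a bounded weighted degree, large enough that $P_t=P(t,\cdot)\in\cV$ for all $t$. The group $G$ acts on $\cV$ by $(xu)(x')=u(x'x)$, and $xu-u$ is zero or has smaller weighted degree than $u$. Hence
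\[
\widetilde G=\cV\rtimes G,\qquad(u,x)(u',x')=(u+xu',xx'),
\]
is nilpotent, and the constants in $\cV$ are central. By Lemma~\ref{frame} we may regard $\widetilde G$ as an $M^{O(1)}$-frame. The frame coordinates are related to $x$ and the coefficients of $u$, in both directions, by polynomial maps with coefficients of height $M^{O(1)}$. Let $\widetilde\Gamma$ be the subgroup of pairs $(u,z)$ in which $u$ has integer coefficients and $z\in\Z^m$. Every coset in $\widetilde G/\widetilde\Gamma$ has a representative of size $M^{O(1)}$.

Define
\[
\tilde g(t)=\big(g(t)P_t,\,g(t)\big),\qquad F\big(s,(u,x)\big)=\sum_{z\in\Z^m}\phi(s,xz^{-1})\,e\big(u(zx^{-1})\big).
\]
At most one term of the sum is nonzero. The function $F$ is smooth and right $\widetilde\Gamma$-invariant. Adding a constant $\alpha$ to $u$ multiplies $F$ by $e(\alpha)$. Also $F(n/N,\tilde g(n))=\phi(n/N,y(n))e(P(v(n)))$, and so
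\begin{equation}\label{large}
\big|\E_{n\in[N]^k}F(n/N,\tilde g(n))\big|\ge1/(2M).
\end{equation}
Apply Lemma~\ref{factor} to $\tilde g$ at the scale $N$, with a large constant $A_1$. We obtain $\tilde g=\tilde\epsilon\,\tilde g'\tilde\rho$, with a parameter $M_1\in[M,M^{O_{A_1}(1)}]$. Here $\tilde g'$ is $(M_1^{A_1},N)$-irrational in an $M_1$-subframe $G'=\R^{m'}$, because $N\ge M^C$ and $C$ is chosen after $A_1$.

\textbf{Step 2: $G'$ contains no nonzero constant.} Suppose that it contains one, and hence all of them. Write $\tilde g'(n)=y'(n)z'(n)$ in the frame $G'$. The coordinates of
\[
\big(z'\tilde\rho(n)\big)^{-1}(z'+w')\,\tilde\rho(n+w)
\]
are polynomials in $(n,z',w,w')$ that vanish for $(w,w')=0$. Their coefficients are rational, with a common denominator $q\le M_1^{O(1)}$. So for integer vectors $n,z'$ the coset $z'\tilde\rho(n)\widetilde\Gamma$ depends only on the class $b=(b_1,b_2)$ of $(n,z')$ modulo $q$. Choose a representative $x_b$ of this coset of size $M^{O(1)}$.

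The function $(s,y')\mapsto F(s,\tilde\epsilon(Ns)y'x_b)$ is $M_1^{O(1)}$-Lipschitz on the unit cube. By Lemma~\ref{equi}, the average in \eqref{large} equals
\[
\E_{b_1\in[q]^k}\int_{[0,1]^k}\int_{G'/q\Z^{m'}}F\big(s,\tilde\epsilon(Ns)\,x\,\tilde\rho(b_1)\big)\,dx\,ds+O\big(M_1^{O(1)-cA_1}\big).
\]
Translating $x$ by the central constant $1/2$ changes the sign of the integrand, so the inner integral vanishes. This contradicts \eqref{large} once $A_1$ is large. We fix such an $A_1$.

\textbf{Step 3: $G'$ is a graph over $G$.} Write
\[
\tilde\epsilon(t)=(u_t,\epsilon_t),\qquad\tilde g'(t)=(u'_t,g'_t),\qquad\tilde\rho(t)=(r_t,\rho_t),
\]
so that $g(t)=\epsilon_tg'_t\rho_t$. Suppose that the projection of $G'$ to $G$ is a proper subalgebra. By nilpotency it remains proper after the derived algebra is added. It is then annihilated by a horizontal character $\eta$ of size $M_1^{O(1)}$, and $\eta\cdot g(t)=\eta\cdot\epsilon_t+\eta\cdot\rho_t$. Clearing the denominators of the last term, we get $\|q'\eta\cdot g\|_N\le M_1^{O(1)}$ for a positive integer $q'\le M_1^{O(1)}$. This contradicts the irrationality of $g$. So $G'$ projects onto $G$.

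It follows that the subspace $G'\cap\cV$ is $G$-invariant. A nonzero element of it of least weighted degree would be fixed by $G$, hence constant. By Step 2, $G'\cap\cV=\{0\}$. Thus $G'=\{(\chi(x),x):x\in G\}$, and by Cramer's rule $\chi\colon G\to\cV$ is a polynomial map with coefficients of height $M_1^{O(1)}$.

\textbf{Step 4: Conclusion.} Since $G'$ is a group, $\chi(xx')=\chi(x)+x\chi(x')$. Evaluate this at the identity $0\in G$, and put $R_0(x)=\chi(x)(0)$. We obtain
\[
\chi(x')(x)=R_0(xx')-R_0(x).
\]
The $\cV$-component of the factorization of $\tilde g$ reads
\[
g(t)P_t=u_t+\epsilon_t\chi(g'_t)+\epsilon_tg'_tr_t .
\]
Evaluate it at $y^{-1}$, and write $z=y^{-1}g(t)$, so that $y^{-1}\epsilon_tg'_t=z\rho_t^{-1}$. This gives
\[
P(t,z)=(R_0+r_t)(z\rho_t^{-1})+u_t(y^{-1})-R_0(y^{-1}\epsilon_t).
\]
Let $R(t,z)$ be the first term on the right. Its coefficients are rational, with a common denominator of size $M_1^{O(1)}$. The other two terms are bounded by $M_1^{O(1)}$ for $t\in[0,N]^k$ and $y\in[0,1]^m$.
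\end{proof}

We return to the setting of Subsection~\ref{arcs}.

\begin{proposition}[Minor arc estimate]\label{minorprop}
One can choose $D=O(1)$ and $H\le M^{O(1)}$, with bounds independent of $A$, such that $|\fm_j^\omega(\xi)|\le\delta$ whenever $j\in\cJ$ and $\iota_\omega\xi\notin\mathfrak M_j$.
\end{proposition}
\begin{proof}
Suppose that $|\fm_j^\omega(\xi)|>\delta$. Expand the congruence condition defining $\omega$ in additive characters. For some $w\in\Z^{k+m}$, the polynomial $P(v)=\xi\cdot U_\omega(v)+w\cdot v/Q$ then satisfies the hypothesis of Theorem~\ref{Weyl}, with $N=2^j$ and with $M^{O(1)}$ in place of $M$. Let $R$ be the polynomial that the theorem provides. Put $\theta(v)=R(v)-R(0)-w\cdot v/Q$ and $\beta=\iota_\omega\xi-\theta$. Then $\beta$ differs from $P-R$ by a constant. So $\theta\in\Sigma_H$ and $|\beta|_j\le H$ for suitable $D$ and $H$.
\end{proof}

\section{The circle method input}\label{input}
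We now gather everything that Section~\ref{final} will use. Fix $r\in\N$; implicit constants may depend on it.

\begin{proposition}\label{cmethod}
For every $\delta\in(0,h]$ there are a finite set $\Omega_\delta$, weights $w_\omega\ge0$ with $\sum_{\omega\in\Omega_\delta}w_\omega\lesssim1$, measurable sets $E_j^\omega\subseteq\T^d$, and smooth multipliers $\mu_j^\omega$ with $|\mu_j^\omega|\le2\cdot1_{E_j^\omega}$, $j\in[J]$, such that the following hold for $(2r)'\le p\le2r$.
\begin{enumerate}
\item[\rm(i)] $|\fm_j-\fm_{j-1}-\sum_\omega w_\omega\mu_j^\omega|\lesssim\delta$ for all $j\in[J]$.
\item[\rm(ii)] $\|\sum_j\gamma_j\mu_j^\omega\|_{p\to p}\lesssim_\varepsilon\delta^{-\varepsilon}$ for every $\omega$, all $|\gamma_j|\le1$ and every $\varepsilon>0$.
\item[\rm(iii)] Each $\xi$ belongs to $\bigcup_\omega E_j^\omega$ for $O(\log(1/\delta))$ values of $j$.
\item[\rm(iv)] For every $\omega$, if $f_j\in\ell^2\cap\ell^p$ and $\hat f_j$ vanishes outside $E_j^\omega$, then
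\[
\bS_p\Big(\sum_{j\le i}f_j:0\le i\le J\Big)\lesssim\log(1/\delta)\sup_{|\gamma_j|\le1}\Big\|\sum_j\gamma_jf_j\Big\|_p .
\]
\end{enumerate}
\end{proposition}

We first work on a single interval $\cJ$. For $j\in\cJ'$ and $\omega\in\Omega$ define
\begin{equation}\label{mu}
\mu_j^\omega(\xi)=\nu_\omega(\xi)\sum_{\theta\in\Sigma_H}W_j^\omega(\iota_\omega\xi-\theta),\qquad E_j^\omega=\{\xi\in\T^d:\iota_\omega\xi\in\Sigma_H+Z_j\}.
\end{equation}
At most one term of the sum is nonzero, so $|\mu_j^\omega|\le2\cdot1_{E_j^\omega}$.

\begin{lemma}\label{approx}
We have $\fm_j^\omega-\fm_{j-1}^\omega=\mu_j^\omega+O(\delta)$. Moreover, $\|\sum_{j\in\cJ'}\gamma_j\mu_j^\omega\|_{p\to p}\lesssim_\varepsilon H^\varepsilon$ for $|\gamma_j|\le1$ and $(2r)'\le p\le2r$.
\end{lemma}
\begin{proof}
Suppose that $\iota_\omega\xi$ is not of the form $\theta+\beta$ with $\theta\in\Sigma_H$ and $|\beta|_{j-1}\le2H$. Then $\mu_j^\omega(\xi)=0$, and Proposition~\ref{minorprop} applies at both scales.

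If it is of this form, put $x=\nu_\omega(\xi)(V_j^\omega-V_{j-1}^\omega)(\beta)$. By Proposition~\ref{majorprop},
\[
\fm_j^\omega(\xi)-\fm_{j-1}^\omega(\xi)=x+O(\delta),\qquad\mu_j^\omega(\xi)=x\,(\Phi_{j-1}-\Phi_{j+l})(\beta).
\]
There is nothing to prove if $\Phi_{j-1}(\beta)=1$ and $\Phi_{j+l}(\beta)=0$. If $\Phi_{j-1}(\beta)\ne1$, then $|\beta|_{j-1}>H$. By disjointness $\iota_\omega\xi$ lies in neither $\mathfrak M_{j-1}$ nor $\mathfrak M_j$, and so $x=O(\delta)$. If $\Phi_{j+l}(\beta)\ne0$, then $\langle\beta\rangle_j\le2/H$. Hence $\beta^*(t,y)=\beta^*(0,y)+O(1/H)$ for $|t|\le2^j$ and $y\in Y$, and again $x=O(\delta)$.

By \eqref{small}, $\sum_j\gamma_jW_j^\omega$ is supported in $\{|\beta|\le2HL^{-c}\}$. For large $A$ we may therefore apply Theorem~\ref{IW}. The second assertion follows from that theorem, Proposition~\ref{cont}, transference by $\iota_\omega$, and the bound $\|\nu_\omega\|_{p\to p}\le1$.
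\end{proof}

\begin{lemma}\label{sparse}
Each $\xi$ belongs to $\bigcup_{\omega\in\Omega}E_j^\omega$ for $O(\log H)$ values of $j\in\cJ'$.
\end{lemma}
\begin{proof}
Fix a representative $\xi\in\R^d$. Let $\Omega'$ be the set of cells with $\xi\in\bigcup_jE_j^\omega$. For $\omega\in\Omega'$ there is a unique decomposition $\iota_\omega\xi=\theta^\omega+\beta^\omega$ with $\theta^\omega\in\Sigma_H$ and $|\beta^\omega|_{j_0}\le2H$.

Since $U_\omega=U(\cdot,\kappa_\omega)$, the element $\iota_\omega\xi$ is a fixed linear function of the vector of monomials of bounded degree in $\kappa_\omega$. These vectors have height $M^{O(1)}$. Choose $\omega_1,\dots,\omega_s\in\Omega'$, $s=O(1)$, whose vectors form a basis for the span of those of all cells in $\Omega'$. For each $\omega\in\Omega'$, Cramer's rule gives rationals $c_i$ of height $M^{O(1)}$ with $\iota_\omega\xi=\sum_ic_i\iota_{\omega_i}\xi$. Thus
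\[
\beta^\omega-\sum_ic_i\beta^{\omega_i}=\sum_ic_i\theta^{\omega_i}-\theta^\omega .
\]
The left side has $|\cdot|_{j_0}$-norm at most $H^{O(1)}$. The right side lies in $q^{-1}\Lambda$ for some $q\le H^{O(1)}$. By Lemma~\ref{sep} both sides vanish.

So all the numbers $\beta^\omega_{\sigma,\tau}$, $\omega\in\Omega'$, are rational combinations of height $M^{O(1)}$ of $O(1)$ fixed real numbers. If $\xi\in E_j^\omega$, then \eqref{annulus} gives $j\deg\sigma=-\log_2|\beta^\omega_{\sigma,\tau}|+O(\log H)$ for some $\sigma\ne0$ and some $\tau$. By Lemma~\ref{cluster}, all such $j$ lie in $O(1)$ intervals of length $O(\log H)$.
\end{proof}

In the next proof we treat some scales by \eqref{RM} and the others by periodicity, as is done in \cite{MST,MSZ3}. The additional step is to factor out the directions in which the arcs are too wide for periodicity to be used.

\begin{lemma}[Multi-frequency estimate]\label{multi}
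Let $1<p<\infty$ and $\omega\in\Omega$. If $f_j\in\ell^2\cap\ell^p$ and $\hat f_j$ vanishes outside $E_j^\omega$ for $j\in\cJ'$, then
\[
\bS_p\Big(\sum_{j\le i}f_j:i\in\cJ\Big)\lesssim\log H\,\sup_{|\gamma_j|\le1}\Big\|\sum_j\gamma_jf_j\Big\|_p .
\]
\end{lemma}
\begin{proof}
Normalize the supremum to be $1$. Put $q=H!$ and $q_1=q^3$.

\textbf{Step 1: Splitting the scales.} We construct integers $\max\cJ=i_0\ge i_1\ge\cdots$ and independent vectors $\lambda_1,\lambda_2,\dots\in\Lambda$ such that $\lambda_1,\dots,\lambda_s$ have $|\cdot|_{i_s}$-norm $O(q_1)$. Let $\cW_s$ be the span of $\lambda_1,\dots,\lambda_s$, with $\cW_0=\{0\}$.

Given $i_s$ and $\cW_s$, let $i_{s+1}$ be the largest $i\in[j_0,i_s]$ for which some vector of $\Lambda\setminus\cW_s$ is within $|\cdot|_i$-distance $q_1$ of $\cW_s$. Subtracting from that vector a suitable integer combination of $\lambda_1,\dots,\lambda_s$, we obtain $\lambda_{s+1}$. If there is no such $i$, put $i_{s+1}=j_0-1$ and stop. This happens for some $s\le\ell$. For a large constant $C$ let
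\[
\cJ_s=\{j:\ i_{s+1}+2\le j\le i_s-C\log q\}.
\]
Only $O(\log q)\le H^{O(1)}$ indices of $\cJ'$ lie in none of the $\cJ_s$. Number them consecutively. By \eqref{RM}, Khintchine's inequality and (S2), the partial sums over these indices contribute $O(\log H)$. By (S1) it remains to bound the partial sums over one nonempty $\cJ_s$.

\textbf{Step 2: Reduction to one frequency.} Put $i_*=i_{s+1}+1$, and give $\cP/\cW_s$ the norm induced by $|\cdot|_{i_*}$. The image of $\Lambda$ is a lattice with no nonzero vector of length at most $q_1$. By (R) there is a linear map $\pi\colon\cP\to\R^{\ell-s}$ with
\[
\ker\pi=\cW_s,\qquad\pi\Lambda=\Z^{\ell-s},\qquad|\pi\beta|\lesssim|\beta|_{i_*}/q_1 .
\]
Let $\psi\colon\T^d\to\T^{\ell-s}$ be the homomorphism induced by $q\pi\iota_\omega$.

Take $j\in\cJ_s$ and $\xi\in E_j^\omega$, say $\iota_\omega\xi=\theta+\beta$ with $\theta\in\Sigma_H$ and $\beta\in Z_j$. Since $q\theta\in\Lambda$, the point $\psi(\xi)$ is represented by $x=q\pi\beta$. We have $|x|\lesssim qH/q_1$, so $|x|\le1/8$ because $H$ is large.

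Write $\beta=\beta'+\beta''$, where $\beta'$ is the orthogonal projection of $\beta\in\R^\ell$ onto $\cW_s$. Then $\beta''$ is a fixed linear function of $x$. By \eqref{small}, $|\beta'|\lesssim H$, and $\lambda_1,\dots,\lambda_s$ are integer vectors with entries $O(q_1)$. By Cramer's rule $\beta'$ is a combination of them with coefficients of size $q^{O(1)}$. Hence
\[
\langle\beta'\rangle_j\le2^{j-i_s}|\beta'|_{i_s}\le2^{j-i_s}q^{O(1)} .
\]
If $C$ is large, this and \eqref{annulus} give $H^{-O(1)}\le\langle\beta''\rangle_j\le H^{O(1)}$.

\textbf{Step 3: Conclusion.} Let $R_i$ be the multipliers of Lemma~\ref{one} for the linear forms $x\mapsto\beta''_{\sigma,\tau}$, $\sigma\ne0$, with exponents $\deg\sigma$. By Step 2 there is a positive integer $n_0=O(\log H)$ such that, for every $j\in\cJ_s$, on the set $E_j^\omega$ we have
\[
R_i\circ\psi=1\quad\text{if }i\le j-n_0,\qquad R_i\circ\psi=0\quad\text{if }i\ge j+n_0 .
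\]
Let $\mathcal R$ be a residue class of $\cJ_s$ modulo $2n_0$, and let $f=\sum_{j\in\mathcal R}f_j$. Then $\|f\|_p\le1$, and
\[
\sum_{j\in\mathcal R,\ j\le i}f_j=f-T[R_{i+n_0}\circ\psi]f
\]
for every integer $i$ in the same class modulo $2n_0$. By Lemma~\ref{one} each class contributes $O(1)$. There are $O(\log H)$ classes, so (S1) completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cmethod}]
Fix $A=O(1)$ large enough for all the preceding arguments. Then $H\le\delta^{-O(1)}$ on each interval $\cJ$. Let $\Omega_\delta$ be the disjoint union of the sets $\Omega$ attached to the $O(1)$ intervals $\cJ$, together with one extra element $*$.

A cell $\omega\in\Omega$ receives the weight $1/|\Omega|$. We use \eqref{mu} for $j\in\cJ'$, and put $\mu_j^\omega=0$ and $E_j^\omega=\emptyset$ for all other $j$. The element $*$ receives the weight $1$. For the $O(\log(1/\delta))$ indices $j\in[J]$ lying in no $\cJ'$ we put $\mu_j^*=\fm_j-\fm_{j-1}$ and $E_j^*=\T^d$. For all other $j$ we put $\mu_j^*=0$ and $E_j^*=\emptyset$.

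For the element $*$, (ii) and (iv) follow from the triangle inequality. Everything else follows from \eqref{cells} and Lemmas~\ref{approx}, \ref{sparse} and~\ref{multi}.
\end{proof}

\section{Proof of Theorem~\ref{quant}: jump and oscillation estimates}\label{final}
The main step is an estimate at dyadic scales.

\begin{proposition}\label{dyadic}
For $1<p<\infty$, $\varepsilon>0$ and any shells satisfying \eqref{shells},
\[
\bS_p(T[\fm_j]f:0\le j\le J)\lesssim_\varepsilon h^{-\varepsilon}\|f\|_p .
\]
\end{proposition}

Choose $r$ with $(2r)'<p<2r$, and put $\Delta_j^\delta=\sum_{\omega\in\Omega_\delta}w_\omega\mu_j^\omega$. For a sequence of multipliers $\mathfrak n=(\mathfrak n_j)_{j\in[J]}$, let $\mathbf C_p(\mathfrak n)$ be the best constant in
\[
\bS_p\Big(\sum_{j\le i}T[\mathfrak n_j]f:0\le i\le J\Big)\le\mathbf C_p(\mathfrak n)\|f\|_p .
\]
By (S1) and parts (ii) and (iv) of Proposition~\ref{cmethod},
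\begin{equation}\label{Lp}
\mathbf C_{p_1}(\Delta^\delta)\lesssim_\varepsilon\delta^{-\varepsilon}\qquad\text{for }(2r)'\le p_1\le2r\text{ and all }\varepsilon>0.
\end{equation}

\subsection{A power saving on \texorpdfstring{$\ell^2$}{l2}}
\begin{lemma}\label{L2}
For $0<\delta\le h$ we have $\mathbf C_2(\Delta^{\delta/2}-\Delta^\delta)\lesssim\delta^{1/2}\log^2(1/\delta)$.
\end{lemma}
\begin{proof}
Let $\omega$ range over the disjoint union of $\Omega_\delta$ and $\Omega_{\delta/2}$, and put
\[
\mathfrak n_j=\Delta_j^{\delta/2}-\Delta_j^\delta,\qquad\Pi_j=\sum_\omega w_\omega1_{E_j^\omega}.
\]
Then $|\mathfrak n_j|\le2\Pi_j$, and $|\mathfrak n_j|\lesssim\delta$ by Proposition~\ref{cmethod}(i). With the convention $0/0=0$, part (iii) gives
\begin{equation}\label{share}
\sum_j|\mathfrak n_j|^2/\Pi_j\le2\sum_j|\mathfrak n_j|\lesssim\delta\log(1/\delta).
\end{equation}
Define $f_j^\omega$ by $\hat f_j^\omega=(\mathfrak n_j/\Pi_j)1_{E_j^\omega}\hat f$. Then $T[\mathfrak n_j]f=\sum_\omega w_\omega f_j^\omega$. By (iii) and Plancherel's theorem, $\|\sum_j\gamma_jf_j^\omega\|_2^2\lesssim\log(1/\delta)\sum_j\|f_j^\omega\|_2^2$ for $|\gamma_j|\le1$. Now (S1), part (iv) and the Cauchy--Schwarz inequality in $\omega$ give
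\begin{align*}
\bS_2\Big(\sum_{j\le i}T[\mathfrak n_j]f:0\le i\le J\Big)^2
&\lesssim\log^3(1/\delta)\sum_\omega w_\omega\sum_j\|f_j^\omega\|_2^2\\
&=\log^3(1/\delta)\int_{\T^d}\sum_j\frac{|\mathfrak n_j|^2}{\Pi_j}\,|\hat f|^2 .
\end{align*}
The lemma follows from \eqref{share}.
\end{proof}

\subsection{Dyadic scales}
\begin{proof}[Proof of Proposition~\ref{dyadic}]
Use (S3) to interpolate Lemma~\ref{L2} with \eqref{Lp}, taking $p_1\in\{(2r)',2r\}$ and a sufficiently small exponent in \eqref{Lp}. This gives $\mathbf C_p(\Delta^{\delta/2}-\Delta^\delta)\lesssim\delta^c$. Sum over $\delta=h,h/2,h/4,\dots$, and use \eqref{Lp} for $\Delta^h$. By (S1) we get $\mathbf C_p(\Delta^{2^{-s}h})\lesssim_\varepsilon h^{-\varepsilon}$, uniformly in $s\in\N$.

By Proposition~\ref{cmethod}(i), $\Delta_j^{2^{-s}h}\to\fm_j-\fm_{j-1}$ uniformly as $s\to\infty$. So the partial sums converge pointwise to $T[\fm_i]f-T[\fm_0]f$, and Fatou's lemma finishes the proof.
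\end{proof}

\subsection{All scales}
\begin{proof}[Proof of Theorem~\ref{quant}]
We compare $\bA_Nf$ with $\bA_{2^j}f$ for $2^j\le N<2^{j+1}$, as in \cite{JSW}. By (S1) and (S2),
\[
\bS_p(\bA_Nf:N\in\N)\lesssim\bS_p(\bA_{2^j}f:j\ge0)+\Big\|\Big(\sum_{j\ge0}V^2(\bA_Nf:2^j\le N\le2^{j+1})^2\Big)^{1/2}\Big\|_p .
\]
The first term is $O(\|f\|_p)$ by Proposition~\ref{dyadic} with $S_j=[2^j]^k$. By \eqref{RM}, the second is
\[
\lesssim\sum_{l\ge0}\Big\|\Big(\sum_{0\le u<2^l}F_{l,u}^2\Big)^{1/2}\Big\|_p,\qquad\text{where}\quad F_{l,u}=\Big(\sum_{j\ge l}|\bA_{N'_j}f-\bA_{N_j}f|^2\Big)^{1/2},
\]
with $N_j=2^j+u2^{j-l}$ and $N'_j=N_j+2^{j-l}$.

Fix $l$ and $u$. The operator $\bA_{N'_j}-\bA_{N_j}$ equals $1-(N_j/N'_j)^k=O(2^{-l})$ times the difference between the averages over $[N'_j]^k\setminus[N_j]^k$ and over $[N_j]^k$. For $j\ge l$ of a fixed parity, take these two sets as $S_{j+1}$ and $S_{j+2}$. For the remaining indices take $S_i=[2^i]^k$. Then \eqref{shells} holds with $h=2^{-l-2}$. Proposition~\ref{dyadic} and the first inequality in (S2), applied for both parities, give
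\[
\|F_{l,u}\|_p\lesssim_\varepsilon2^{-l+\varepsilon l}\|f\|_p .
\]
With $\bar p=\min(p,2)$ we conclude that
\[
\Big\|\Big(\sum_uF_{l,u}^2\Big)^{1/2}\Big\|_p\le\Big(\sum_u\|F_{l,u}\|_p^{\bar p}\Big)^{1/\bar p}\lesssim_\varepsilon2^{-l(1-1/\bar p-\varepsilon)}\|f\|_p .
\]
This is summable in $l$ once $\varepsilon<1-1/\bar p$. Hence \eqref{goal} holds, and with it Theorems~\ref{quant} and~\ref{Main}.
\end{proof}

\end{document}
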